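\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\ii}{{\rm i}}
\newcommand{\jj}{\mathtt j}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sD}{\mathsf D}
\newcommand{\sT}{\mathsf T}
\newcommand{\ft}{\mathfrak t}
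\newcommand{\fe}{\mathfrak e}
\newcommand{\ep}{\epsilon}
\newcommand{\bc}{\mathbf c}

\begin{document}

\title[Full-dimensional tori for the Camassa--Holm equation]{Full-dimensional KAM tori for the dispersive Camassa--Holm equation with quasi-linear perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct full-dimensional invariant tori for quasi-linear Hamiltonian perturbations of the dispersive Camassa--Holm equation on the circle, without external parameters. The tori are Lagrangian, their frequencies are rationally independent, and the linearized equation along them is reducible. The result holds for every analytic Hamiltonian density of order at least five, and remains true after adding almost any cubic and quartic terms. The proof has two parts: (a) a Newton scheme which opens one Fourier mode with a complex amplitude; (b) a boundary uniqueness argument which passes infinitely many twist conditions from each torus to the next. No estimate uniform in the number of modes is needed.
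\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the perturbed dispersive Camassa--Holm (CH) equation
\begin{equation}\label{dch}
u_t-u_{xxt}-6u_x+2u_{xxx}=6uu_x-4u_xu_{xx}-2uu_{xxx}+\partial_x\big[f_u(u,u_x)-\partial_xf_p(u,u_x)\big]
\end{equation}
for real functions of zero mean on $\T=\R/2\pi\Z$. The density $f(u,p)$ is real analytic near the origin and vanishes there to order at least three. The perturbation contains as many derivatives as the linear part, and the equation has no external parameter. We show that \eqref{dch} has invariant tori on which every Fourier mode carries its own independent frequency.

The KAM theory of finite-dimensional tori for one-dimensional PDEs is well developed. Kuksin and P\"oschel \cite{KP} showed how the amplitudes can replace external parameters. Quasi-linear equations were reached by Baldi, Berti and Montalto \cite{BBM1,BBM2}; see also \cite{BBHM} for water waves. For weakly dispersive shallow water models we mention Yuan \cite{Yu}, and the work of Feola, Giuliani and Procesi \cite{FGP} on the Degasperis--Procesi equation.

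The CH equation \cite{CH} is completely integrable, and its natural invariant sets on the circle are tori of infinite dimension \cite{CM}. Wu, Fu and Qu \cite{WFQ1} proved, in a reversible setting, that the linearization of \eqref{dch} at a small quasi-periodic function is reducible for most frequencies. Their motivation was the persistence of invariant tori, and the finite-dimensional KAM theory of the perturbed equation is the subject of \cite{WFQ2}.

Much less is known about infinite-dimensional tori. The constructions of Bourgain \cite{Bo1,Bo2} and P\"oschel \cite{Po} use infinitely many external parameters, as does the result of Corsi, Montalto and Procesi \cite{CMP} on a forced quasi-linear Airy equation. Without parameters, tori supported on a sparse set of modes were obtained by Bernier, Gr\'ebert and Robert \cite{BGR} for the nonlinear Schr\"odinger equation (NLS), by Wu and Yuan \cite{WY} for a perturbed mKdV equation, and by Huang \cite{Hu} for generalized Benjamin--Ono equations. Bernier and Procesi \cite{BP} removed the sparseness for NLS and obtained Lagrangian tori. These four equations are semilinear. To our knowledge, for non-integrable Hamiltonian PDEs on the circle without parameters, no infinite-dimensional torus was known in the quasi-linear case, and no full-dimensional torus was known for any unbounded nonlinearity (see \cite[Table 1]{WY}).

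We now describe the Hamiltonian setting. Write $\langle h\rangle$ for the mean in $x$, and let $H^k_0$ be the Sobolev space of real functions of zero mean. Equation \eqref{dch} reads
\[
u_t=X(u):=J\nabla H(u),\qquad J=\Lambda\partial_x,\quad \Lambda=(1-\partial_{xx})^{-1},
\]
where $H(u)=\langle F(u,u_x)\rangle$ and $F=3u^2+p^2+u^3+up^2+f$. The symplectic form $\varrho(h,k)=\langle (J^{-1}h)k\rangle$ is continuous on $H^{1/2}_0$. The linear frequencies are the rational numbers
\[
2j+\lambda_j,\qquad \lambda_j=\frac{4j}{1+j^2}.
\]
We give $\T^\N$ the product topology. Our main result is the following.

\begin{thm}\label{thm1}
Suppose that $f$ is real analytic and vanishes to order at least five at the origin. Then every neighborhood of $0$ in any $H_0^k$ contains Lagrangian invariant tori of \eqref{dch}, homeomorphic to $\T^\N$, on which the flow is a translation with rationally independent frequencies. The linearized equation along these tori is reducible.
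\end{thm}

\begin{cor}\label{cor}
The solutions on these tori are global, analytic in $x$, and almost periodic but not quasi-periodic in time. The solutions of the linearized equation along them satisfy $\|h(t)\|_{H^k}\le C_k(1+|t|)\|h(0)\|_{H^k}$ for all $k\ge1$.
\end{cor}

Theorem \ref{thm1} is the case $\bc=0$ of the next result, in which $\bc\in\R^9$ is the vector of Taylor coefficients of $f$ of degrees three and four.

\begin{thm}[Full-dimensional tori]\label{thm2}
There is a countable union $\mathcal X$ of proper algebraic subsets of $\R^9$, with $0\notin\mathcal X$, such that the following holds for every real analytic $f$ with $\bc\notin\mathcal X$. Given $\sigma_0,\delta_0>0$, there are $\varpi\in\R^\N$ and a continuous function $U$ on $\T^\N\times\{|{\rm Im}\,x|\le\sigma_0\}$ with $|U|\le\delta_0$. It is holomorphic and $2\pi$-periodic in $x$, real of zero mean on $\T$, and has these properties.

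{\rm (1)} The map $\theta\mapsto U(\theta,\cdot)$ is injective, the $\varpi_j$ are rationally independent, and $u=U(\theta+\varpi t,x)$ solves \eqref{dch} for every $\theta$.

{\rm (2)} For every $\theta$, the derivatives $\partial_{\theta_j}U(\theta)$ exist in $H^{1/2}_0$, and their closed span is equal to its own $\varrho$-orthogonal.

{\rm (3)} There are invertible operators $\Upsilon(\theta)$ and a constant operator $\mathcal B$ with $\mathcal B^2=0$ such that $h=\Upsilon(\theta+\varpi t)z$ transforms $h_t=DX(u)h$ into $z_t=\mathcal Bz$. On each $H^k_0$ the operator $\mathcal B$ is bounded, and $\Upsilon^{\pm1}$ are uniformly bounded and strongly continuous.

Moreover, for every $n\ge3$, the vectors $\big(\frac{\varpi_j-j\varpi_1}{\varpi_2-2\varpi_1}\big)_{3\le j\le n}$ realized by such tori form a set of positive outer Lebesgue measure in $\R^{n-2}$.
\end{thm}

Some exceptional set is necessary, since for $f=-u^3-up^2$ the equation is linear with rational frequencies. Property (2) is what we mean by full dimension; it plays the role of the Lagrangian tangent cone in \cite{BP}. As in \cite{BGR,BP}, the amplitudes decrease very fast, and we do not claim that the tori are typical. Unlike \cite{WFQ1}, we assume no reversibility, but we do need $f$ to be analytic.

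The ideas of the proof and the plan of the paper are as follows. As in \cite{Po,BB,BGR}, we add one mode at a time. The difficulty is to keep a twist condition through infinitely many steps. In \cite{BGR,BP,WY} this is done by estimates on the amplitude--frequency map which are uniform in the dimension and rest on dispersion. Here the three-wave divisors $\lambda_j+\lambda_k-\lambda_{j+k}$ tend to zero, and we use no such estimate. Instead, we express the twist as the non-vanishing of countably many determinants, involving all the modes not yet opened. We prove that each determinant is a quasi-analytic function of the new amplitude. Its value at amplitude zero is a determinant of the previous torus, so it is nonzero at almost every admissible amplitude. The use of boundary uniqueness theorems to obtain quasi-analyticity in small divisor problems comes from Marmi and Sauzin \cite{MS} and Carminati, Marmi and Sauzin \cite{CMS}.

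In Section 2 we fix the norms and solve the homological equations.

In Section 3 we straighten the transport term by a change of the space variable, as in \cite{BBM1,FGMP,WFQ1}. That the remainder then has order $-1$ was shown in \cite{WFQ1}. We combine invariance, straightening and reducibility in one holomorphic equation, in the spirit of the parametrization method \cite{LGJV}.

In Section 4 we formulate the twist condition and state the inductive step, Theorem \ref{open}.

In Section 5 we solve the equation of Section 3 for complex values of the new amplitude.

In Section 6 we give the measure estimates and the quasi-analyticity argument, and we prove the main results.

The appendices contain the computations at $u=0$ and two facts from function theory.

\section{Preliminaries}

Fix $\sigma=\max\{1,2\sigma_0\}$. In dimension $n\ge0$ the angles are $\theta\in\T^n$. We put $\jj=(1,\dots,n)$, $\partial_i=\partial_{\theta_i}$ and $e_j=e^{\ii jx}$. For integer vectors, $|l|$ is the $\ell^1$ norm and $\langle l\rangle=1+|l|$. Constants may depend on $n$ and on the torus being perturbed.

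\begin{defi}
A function has \emph{charge} $p\in\Z$ if it has the form $h=\sum_{l\in\Z^n}h_le^{\ii l\cdot\theta}e_{\jj\cdot l+p}$. We write $[h]=h_0$. An \emph{operator} is a $\theta$-dependent linear map of the form $Re_j=\sum_lR(l,j)e^{\ii l\cdot\theta}e_{j+\jj\cdot l}$. For $s\ge0$ and $k=0,1$ we set
\[
\|h\|_s=\sum_le^{s|l|+\sigma|\jj\cdot l|}|h_l|,\qquad
|R|_{-k,s}=\sum_le^{s|l|+\sigma|\jj\cdot l|}\sup_j\,\langle j\rangle^k|R(l,j)|,
\]
and we say that $R$ has order $-k$. An object is \emph{analytic} if its norm is finite for some $s>0$.
\end{defi}

The norm $\|\cdot\|_s$ is submultiplicative, and multiplication by a function $h$ of charge $0$ is an operator of order $0$ and norm $\|h\|_s$. Directly from the definitions,
\begin{equation}\label{alg}
\begin{gathered}
\|Ah\|_s\le|A|_{0,s}\|h\|_s,\qquad |AR|_{-k,s}\le|A|_{0,s}|R|_{-k,s},\\
|RA|_{-1,s}\le|R|_{-1,s}\big(|A|_{0,s}+|[\partial_x,A]|_{0,s}\big).
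\end{gathered}
\end{equation}
An object in dimension $n-1$ is also one in dimension $n$, with the same norms.

We shall keep the frequencies fixed and vary instead the time scale and the moving frame. For $\mu,\dot\mu\in\C^2$ let
\[
X_\mu=(1+\mu_1)X+\mu_2\partial_x,\qquad Y_{\dot\mu}=\dot\mu_1X+\dot\mu_2\partial_x .
\]
The field $X_\mu$ is Hamiltonian, with density $F_\mu=(1+\mu_1)F+\frac12\mu_2(u^2+p^2)$. If $U$ has charge $0$, then $\partial_xU=\jj\cdot\partial_\theta U$. Hence a real solution of
\begin{equation}\label{inv}
\omega\cdot\partial_\theta U=X_\mu(U),\qquad\omega\in\R^n,
\end{equation}
gives solutions $U(\theta+\varpi t,x)$ of \eqref{dch} with
\begin{equation}\label{phys}
\varpi=(\omega-\mu_2\jj)/(1+\mu_1).
\end{equation}
We write $\cL=\omega\cdot\partial_\theta-DX_\mu(U)$, and $X''$, $X'''$ for the higher derivatives of $X_\mu$ at $U$. The quantities $Y_{\dot\mu}$ and $DY_{\dot\mu}$ are also evaluated at $U$. Let $\bar\varrho$ be the $\theta$-average of the bilinear form $\varrho$.

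\begin{lemma}\label{ham}
For any small smooth $U$ of zero mean, the operators $\cL$ and $DY_{\dot\mu}$ are skew for $\bar\varrho$, the form $\varrho(X''[\cdot,\cdot],\cdot)$ is symmetric, and
\[
\bar\varrho(\partial_iU,\partial_kU)=\bar\varrho(X_\mu(U),\partial_kU)=\bar\varrho(Y_{\dot\mu},\partial_kU)=0 .
\]
\end{lemma}
\begin{proof}
The first assertions express the symmetry of the derivatives of a Hamiltonian. Next, $J^{-1}\partial_i\partial_k$ is skew in $L^2(\T^{n+1})$. Finally, $\varrho(J\nabla K(U),\partial_kU)=\partial_kK(U)$ has zero average for any Hamiltonian $K$.
\end{proof}

\begin{defi}[Normal forms]
An index $j$ is \emph{tangential} if $0<|j|\le n$ and \emph{normal} if $|j|>n$. Let $\mathtt e_1,\dots,\mathtt e_n$ be the basis of $\Z^n$, and put $\mathtt e_{-j}=-\mathtt e_j$. The functions $\psi_j=e^{\ii\mathtt e_j\cdot\theta}e_j$, with $j$ tangential, span a space $\E$. Let $P$ be the Fourier projection onto it.

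Consider the pairs $(l,j)$ with $j\ne0$ and $j':=j+\jj\cdot l\neq0$. Such a pair is \emph{resonant} if $l=0$, or if $j,j'$ are tangential and $l=\mathtt e_{j'}-\mathtt e_j$. A \emph{normal form} is an operator of order $-1$ supported on the resonant pairs.
\end{defi}

Given $\omega\in\R^n$, $m\in\C$ and a normal form $\cN$, put
\[
\sT=\omega\cdot\partial_\theta-m\partial_x,\qquad \sD=\sT-\cN,\qquad B=\sD|_\E .
\]
Then $\sD$ commutes with $P$. For normal $j$ we write $\cN e_j=\ii d_je_j$ and $\Omega_j=mj+d_j$, so that $d_j=O(1/j)$. For tangential $j$ we put $\Omega_j=\omega\cdot\mathtt e_j$. The Melnikov condition $\mathrm M(\gamma,\tau)$ is
\[
|\delta(l,j)|\ge\gamma\langle l\rangle^{-\tau}\ \text{ for all non-resonant }(l,j),\qquad \delta(l,j):=\omega\cdot l+\Omega_j-\Omega_{j+\jj\cdot l}.
\]

\begin{lemma}[Homological equations]\label{hom}
Let $n\ge1$ and $0<\vartheta\le1$. Suppose that $|\delta(l,j)|\ge\vartheta$ for all non-resonant pairs with $|l|\le N+1$, and that $\|B^2\|\le\vartheta^3/C$. Consider the equations
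\begin{equation}\label{homeq}
\sT\chi-\hat m=h,\qquad \sD\zeta=(I-P)k,\qquad[\sD,Z]+\hat\cN=R,
\end{equation}
where $h,k$ have charge $0$, $k$ has zero mean, and $R$ is an operator of order $-1$ on functions of zero mean. After removing from the data some harmonics with $|l|>N$, they have solutions with $\hat m\in\C$, $P\zeta=0$ and $\hat\cN$ a normal form. The norms of the solutions are at most $C\vartheta^{-3}$ times those of the data. For $s\le1$, $C$ depends only on $n$ and a bound for $\|B\|$.

If $B^2=0$ and $\mathrm M(\gamma,\tau)$ holds, then \eqref{homeq} has exact analytic solutions for analytic data.
\end{lemma}
\begin{proof}
The operator $\sD$ acts on $e^{\ii l\cdot\theta}e_j$, for normal $j$, as the scalar $\ii(\omega\cdot l-\Omega_j)$. It acts on $e^{\ii l\cdot\theta}\E$ as $\ii\omega\cdot l+B$. So the three operators split into blocks of dimension at most $4n^2$, within which $l$ varies by at most $4$. Each block is $\ii\delta+S$, where $S$ is zero, left or right multiplication by $\pm B$, or $[B,\cdot]$. The numbers $\delta$ are respectively
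\[
\omega\cdot l-m\jj\cdot l=\lim_{j\to\infty}\delta(l,j),\qquad
\omega\cdot l-\Omega_{\jj\cdot l}=\delta(l-\mathtt e_1,1),\qquad\delta(l,j).
\]
The resonant blocks are accounted for by $\hat m$, $P$ and $\hat\cN$. On every other block containing a harmonic with $|l|\le N$, use $\|S^3\|\le C\|B^2\|$ and
\[
(\ii\delta+S)^{-1}=\big((\ii\delta)^2-\ii\delta S+S^2\big)\big((\ii\delta)^3+S^3\big)^{-1}.
\]
Under the last hypothesis this formula applies to all non-resonant blocks, with a loss polynomial in $l$.
\end{proof}

We always use the solutions given by this proof. They depend holomorphically on $m$ and $\cN$, and they commute with complex conjugation and with translations of $\theta$.

\section{Regularization}

Put $a=\partial_p^2F_\mu$ and $b=\partial_u^2F_\mu-\partial_x(\partial_u\partial_pF_\mu)$, evaluated at $(U,U_x)$. Since $-\Lambda\partial_{xx}=I-\Lambda$,
\begin{equation}\label{DX}
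DX_\mu(U)=a\partial_x+\Lambda(\partial_x\circ b-a\partial_x).
\end{equation}
For $\beta$ of charge $0$, let $(\cA h)(\theta,x)=h(\theta,x+\beta(\theta,x))$ and $g=(1+\beta_x)^{-1}$. Let $\Pi h=h-\langle h\rangle$. Then
\begin{equation}\label{rules}
\begin{gathered}
\cA\partial_x\cA^{-1}=g\partial_x,\qquad\cA\partial_i\cA^{-1}=\partial_i-(\partial_i\beta)g\partial_x,\\
\Pi^\beta h:=\cA\Pi\cA^{-1}h=h-\langle(1+\beta_x)h\rangle,\\
\cA\Lambda\cA^{-1}=\Lambda(I-W)^{-1},\qquad W=\big((g^2-1)\partial_{xx}+gg_x\partial_x\big)\Lambda .
\end{gathered}
\end{equation}
The map $\cC=\Pi\cA^{-1}$ is invertible on functions of zero mean, with inverse $\Pi\cA$. Changing variables in the integral gives
\begin{equation}\label{form}
\varrho(\cC h,\cC k)=\langle(\partial_x^{-1}\tilde h)\tilde k\rangle-\langle h_xk\rangle,\qquad\tilde h=(1+\beta_x)\Pi^\beta h .
\end{equation}

Our unknown is $w=(V,\mu,\beta,m,\Psi,\cN)$. Here $V$ has charge $0$ and zero mean, $\Psi$ is an operator of order $-1$ on functions of zero mean, and $\cN$ is a normal form. We write $\|w\|_s$ for the sum of the norms, and we set
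\[
U=\cC V,\qquad\Phi=I+\Psi,\qquad M=\cC\Phi,\qquad\cG(\zeta,\zeta')=\bar\varrho(M\zeta,M\zeta').
\]
We always assume that
\begin{equation}\label{small}
\|w\|_\circ:=\|V_x\|_0+|\mu|+\|\beta\|_0+\|\beta_{xx}\|_0+|\Psi|_{-1,0}<c_0,
\end{equation}
where $c_0>0$ is small and depends only on $f$, not on $n$.

For complex $\beta$ we take the right-hand sides of \eqref{rules} and \eqref{form} as definitions. This gives a meaning to expressions such as $M^{-1}X''[M\zeta,M\zeta']$ and $\cG(\zeta,\zeta')$, in which no composition remains. They are holomorphic in $w$ and lose only finitely many derivatives. Identities between them extend from real to complex $w$ by analytic continuation. All formulas below are understood in this way when $w$ is complex.

Define $\cR=\Pi\cA\Lambda(\partial_x\circ b-a\partial_x)\cA^{-1}\Pi^\beta$, and define $\cF(w)=(E_1,E_2,E_3)$ by
\[
\begin{gathered}
E_1=\cC^{-1}\big(\omega\cdot\partial_\theta U-X_\mu(U)\big),\qquad E_2=\sT\beta+\cA a-m,\\
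E_3=[\sT,\Phi]-\cR\Phi+\Phi\cN .
\end{gathered}
\]
The component $E_3$ is measured in the norm of order $-1$.

\begin{prop}[Conjugation]\label{conj}
{\rm (1)} Let $w_*$ be analytic and satisfy \eqref{small}. There are $s_0,C>0$ such that, for all $s\le s_0$, the map $\cF$ is holomorphic with $\|\cF\|_s\le C$ on the ball $\|\langle\partial_\theta\rangle^3(w-w_*)\|_s<1/C$.

{\rm (2)} We have $\cC^{-1}\cL M=\Phi\sD+\mathcal E$, where $\mathcal E=E_3-\Pi gE_2\partial_x\Phi$.

{\rm (3)} Write a variation $\hat w$ of $w$ in the form
\begin{equation}\label{var}
\hat\beta=(1+\beta_x)\chi,\qquad\hat V=\Phi\zeta+\Pi(\chi V_x),\qquad\hat\Psi=\Phi Z .
\end{equation}
Then the variation of $U$ is $M\zeta$. If $\hat a$ and $\hat\cR$ are the variations of $a$ and $\cR$, then
\begin{align*}
dE_1[\hat w]&=\Phi(\sD\zeta-M^{-1}Y_{\hat\mu})+\mathcal E\zeta+\Pi(\chi\partial_xE_1),\\
dE_2[\hat w]&=(1+\beta_x)(\sT\chi-\hat m)+\cA\hat a+\chi\partial_xE_2,\\
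dE_3[\hat w]&=\Phi([\sD,Z]+\hat\cN)-\hat m[\partial_x,\Phi]-\hat\cR\Phi+E_3Z .
\end{align*}
Here $\hat a$ depends only on $(\zeta,\hat\mu)$, and $\hat\cR$ only on $(\zeta,\hat\mu,\chi)$.
\end{prop}
\begin{proof}
(1) For small $s_0$, \eqref{small} holds on the ball with $s$ in place of $0$. So $g$ and $(I-W)^{-1}$ are given by convergent Neumann series, and $\cA U=\Pi^\beta V$ and $\cA U_x=gV_x$ can be substituted in the Taylor series of $F$. It remains to check the order of $\cR$. We have
\[
\cR=\Pi\Big(g\partial_x\Lambda(I-W)^{-1}(\cA b-\cA a)+\Lambda(I-W)^{-1}g\,(\cA a)_x\Big)\Pi^\beta .
\]
By \eqref{alg} this has order $-1$, with a bound involving three derivatives of $V$ and $\beta$.

(2) By \eqref{DX} and \eqref{rules}, $\cC^{-1}\cL\cC=\omega\cdot\partial_\theta-\Pi g(\omega\cdot\partial_\theta\beta+\cA a)\partial_x-\cR$. The coefficient of $\partial_x$ equals $m+gE_2$, and $(\sT-\cR)\Phi=\Phi\sD+E_3$.

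(3) The variation of $\cA$ is $\chi\partial_x\cA$. This gives the variation of $U$ and, by (2), that of $E_1$; thus $\Phi\zeta$ is Alinhac's good unknown \cite{Al}. For $E_2$, use
\[
\sT\hat\beta+\chi\partial_x\cA a=(1+\beta_x)\sT\chi+\chi\partial_x(\sT\beta+\cA a).
\]
For $E_3$, use $[\sT,\Phi Z]-\cR\Phi Z=E_3Z+\Phi([\sT,Z]-\cN Z)$.
\end{proof}

\begin{defi}
A \emph{reduced torus} of frequency $\omega$ is an analytic $w$ satisfying \eqref{small}, $\cF(w)=0$ and $B^2=0$.
\end{defi}

A reduced torus solves \eqref{inv}, and it satisfies
\[
\cL M=M\sD,\qquad \cA(\omega\cdot\partial_\theta-a\partial_x)\cA^{-1}=\sT .
\]
For normal $j$, the function $\phi_j:=Me_j$ has charge $j$ and solves $(\cL+\ii\Omega_j)\phi_j=0$.

We use on $H^{1/2}_0$ the norm $\|h\|_\varrho^2=\sum_j(1+j^2)|j|^{-1}|h_j|^2$, so that $|\varrho(h,k)|\le\|h\|_\varrho\|k\|_\varrho$.

\begin{lemma}\label{odd}
Under \eqref{small}, for all real $\theta$,
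\begin{equation}\label{near}
|\varrho(Mh,Mk)-\varrho(h,k)|\le\tfrac14\|h\|_\varrho\|k\|_\varrho .
\end{equation}
For normal $j$, the sum $\Omega_j+\Omega_{-j}$ is a linear function of $\mathcal E$, with coefficients holomorphic in $w$. In particular $\Omega_{-j}=-\Omega_j$ on a reduced torus, and the $\Omega_j$ are real if the torus is real.
\end{lemma}
\begin{proof}
A shift by $p$ in Fourier space has norm at most $Ce^{|p|}$ on $H^{1/2}$. So $\Psi(\theta)$ has norm at most $Cc_0$ there, with an absolute constant, and \eqref{near} follows from \eqref{form}. Hence $\cG(e_j,e_{-j})\neq0$. By Lemma \ref{ham} and Proposition \ref{conj}(2), the quantity
\[
\cG(\sD e_j,e_{-j})+\cG(e_j,\sD e_{-j})=-\ii(\Omega_j+\Omega_{-j})\cG(e_j,e_{-j})
\]
is linear in $\mathcal E$. Finally, reality of $\cN$ and $m$ gives $\Omega_{-j}=-\overline{\Omega_j}$.
\end{proof}

A real reduced torus $w$ of dimension $n$ is therefore also a reduced torus of dimension $n+1$, with $\omega_{n+1}=\Omega_{n+1}$ and with $B$ replaced by $B\oplus0$. We call it the \emph{extension} of $w$.

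\section{The twist condition}

\begin{defi}
A reduced torus is \emph{non-resonant} if it satisfies some $\mathrm M(\gamma,\tau)$ and if, for all normal $j,k$ with $j+k\ne0$, the sequences
\begin{equation}\label{third}
\omega\cdot l+\Omega_j+\Omega_k-\Omega_{\jj\cdot l+j+k}\quad(\jj\cdot l+j+k\ne0),\qquad\quad\omega\cdot l+\Omega_k-m(\jj\cdot l+k)
\end{equation}
are bounded below in modulus by $A^{-1}\langle l\rangle^{-A}$. The constant $A$ may depend on $j$ and $k$.
\end{defi}

Let $w$ be non-resonant. Put $y=\cA^{-1}x$, so that $(\omega\cdot\partial_\theta-a\partial_x)y=-m$. Regard $a$ as a function of $(U,\mu)$, and put $a_k=D_Ua[\phi_k]$. The block inversion of Lemma \ref{hom}, with the divisors \eqref{third}, gives unique solutions $\phi_{jk}$ and $y_k$, of charges $j+k$ and $k$, of
\[
(\cL+\ii\Omega_j+\ii\Omega_k)\phi_{jk}=X''[\phi_j,\phi_k],\qquad(\omega\cdot\partial_\theta-a\partial_x+\ii\Omega_k)y_k=a_ky_x .
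\]
For normal $j$ and $k>n$ define
\[
C_{jk}=\begin{cases}X'''[\phi_j,\phi_k,\phi_{-k}]+X''[\phi_{jk},\phi_{-k}]+X''[\phi_{j,-k},\phi_k],&|j|\ne k,\\[2pt]
\frac12X'''[\phi_j,\phi_j,\phi_{-j}]+\frac12X''[\phi_{jj},\phi_{-j}],&|j|=k.\end{cases}
\]

\begin{defi}
A \emph{deformation} of $w$ is a triple $(\eta,h,\dot\mu)$ such that
\begin{equation}\label{def}
\cL h=Y_{\dot\mu}+\sum_{k>n}\eta_kX''[\phi_k,\phi_{-k}].
\end{equation}
Here $\eta=(\eta_k)_{k>n}$ is a finitely supported complex sequence, and $M^{-1}h$ is analytic of charge $0$ and zero mean. The combinations of the triples $(0,\partial_iU,0)$ are the \emph{trivial} deformations. With $\dot a=Da[h,\dot\mu]+\sum\eta_kD_U^2a[\phi_k,\phi_{-k}]$, we define linear functionals $\dot\Omega_j$, for normal $j$, and $\dot m$ by
\begin{align}
\ii\dot\Omega_j&=\Big[M^{-1}\Big(X''[h,\phi_j]+DY_{\dot\mu}\phi_j+\sum_{k>n}\eta_kC_{jk}\Big)\Big],\label{dO}\\
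\dot m&=\Big[\cA\Big(\dot a\,y_x+\sum_{k>n}\eta_k(a_k\partial_xy_{-k}+a_{-k}\partial_xy_k)\Big)\Big].\label{dm}
\end{align}
\end{defi}

One should think of $\eta_k$ as an infinitesimal squared amplitude given to the $k$-th mode. For $\eta=0$, formulas \eqref{def}--\eqref{dm} result from differentiating the equations for $U$, $\phi_j$ and $y$. They therefore give the derivatives of $\Omega_j$ and $m$ along any family of tori of frequency $\omega$. In particular, the functionals vanish on trivial deformations. For $\eta=0$ we also have
\[
\ii\dot\Omega_j\,\bar\varrho(\phi_j,\phi_{-j})=\bar\varrho\big(X''[h,\phi_j]+DY_{\dot\mu}\phi_j,\phi_{-j}\big),
\]
because $\phi_{-j}$ is $\bar\varrho$-orthogonal to the range of $\cL+\ii\Omega_j$. By Lemma \ref{ham} the right-hand side is even in $j$. Thus $\dot\Omega_{-j}=-\dot\Omega_j$ when $\eta=0$.

For $N\ge1$, let $\cZ_N$ consist of $\mu_2$ and of all nonzero linear forms
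\[
q\Omega_{N+1}+\Omega_{j_1}+\dots+\Omega_{j_d}\ \ (0\le d\le3),\qquad q\Omega_{N+1}+pm,\qquad q\Omega_{N+1}+pm+\Omega_{j_1}.
\]
Here $p,q\in\Z$ and $|j_i|>N+1$, and we use the convention $\Omega_{-j}=-\Omega_j$. For $N\ge n$, each form $\Gamma\in\cZ_N$ defines a functional $\dot\Gamma$ on deformations.

\begin{defi}
For $N\ge n$, let $\mathcal V_N$ be the space of deformations, modulo trivial ones, such that $\eta_k=0$ for $k>N$ and $\dot\Omega_j=0$ for $n<j\le N$. The torus has \emph{twist} if, for every $N\ge n$,

(T1) the map $(\dot\Omega_{N+1},\dot m):\mathcal V_N\to\C^2$ is an isomorphism;

(T2) if $N\ge1$, no functional $\dot\Gamma$ with $\Gamma\in\cZ_N$ vanishes identically on $\mathcal V_N$.

A real reduced torus is \emph{good} if it and its extension are non-resonant, it has twist, and $\theta\mapsto U(\theta)$ is a smooth embedding of $\T^n$ in $L^2(\T)$.
\end{defi}

The origin $u=0$ is a reduced torus of dimension $0$, which is studied in Appendix A. It is not good, because its extension has one four-wave resonance.

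\begin{thm}[Opening a mode]\label{open}
There is a set $\mathcal X$ as in Theorem \ref{thm2} with the following property. Let $w_*$ be a good torus of dimension $n-1\ge1$, or let $n=1$, $w_*$ be the origin and $\bc\notin\mathcal X$. Then there is a family $w(\ep,\kappa)$ in dimension $n$, real and smooth in some norm $\|\cdot\|_s$ with $s>0$, for small real $\ep$ and $|\kappa|\le1$, such that
\[
w(0,\kappa)=w_*,\qquad U=U_*+\ep M_*(\psi_n+\psi_{-n})+O(\ep^2).
\]
For every $\ep_0>0$ there is a set of positive measure of parameters $(\ep,\kappa)$, with $0<\ep<\ep_0$, at which $w$ is a good torus with the same frequency as the extension of $w_*$. On this set $\Omega_{n+1}$ and $\mu_2$ have nonzero gradients.
\end{thm}

The next two sections prove this theorem. Throughout them $w_*$ is identified with its extension, and a star denotes a quantity computed at $w_*$. Deformations of $w_*$ are always those in dimension $n-1$. When $n=1$ we assume $\bc\notin\mathcal X_0$, where $\mathcal X_0$ is given by Proposition \ref{origin}. Thus in all cases $w_*$ has twist, and its extension satisfies a Melnikov condition.

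\section{The KAM scheme}

\subsection{The finite-dimensional system}
Split $\E=\E'\oplus\E''$, where $\E''$ is spanned by $\psi_{\pm n}$, and let $P',P''$ be the Fourier projections. The vectors
\[
\ft_i^*=M_*^{-1}\partial_iU_*\quad(i<n),\qquad\ft_n^*=\ii(\psi_n-\psi_{-n})
\]
lie in $\ker\sD_*\subset\E$. They are independent and mutually $\cG_*$-orthogonal. The spaces $\E'$ and $\E''$ are $\cG_*$-orthogonal, and $\cG_*$ is non-degenerate on each of them by \eqref{near}. Choose real $G_1,\dots,G_{n-1}\in\E'$ and $G_n\in\E''$ with $\cG_*(G_i,\ft_k^*)=\delta_{ik}$. Then the $\ft_i^*$ and $G_i$ form a basis of $\E$.

A deformation of $w_*$ with $\eta=0$ is determined by its \emph{coordinates} $(PM_*^{-1}h,\dot\mu)\in\E'\times\C^2$. By (T1) for $N=n-1$, there is a real deformation $v^0=(0,h^0,\dot\mu^0)$ with $\dot\Omega_n=0$ and $\dot m=1$. The coordinates of $v^0$ and of the trivial deformations span a subspace of dimension $n$. Let $\mathbb F$ be a complement invariant under conjugation, so that $\dim\mathbb F=n$. By (T1) again,
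\begin{equation}\label{uniq}
\text{a deformation with $\eta=0$, $\dot\Omega_n=0$ and coordinates in $\mathbb F$ is zero.}
\end{equation}

By Proposition \ref{conj}(3) and Lemma \ref{hom}, the pairs $(\zeta,\hat\mu)=(\psi_n+\psi_{-n},0)$ and $(M_*^{-1}h^0,\dot\mu^0)$ extend to real analytic vectors $w_1,w_2\in\ker d\cF(w_*)$. The first contains only the harmonics $e^{\pm\ii\theta_n}$ of the last angle, and the second does not depend on it. We put
\[
U_1=M_*(\psi_n+\psi_{-n})=\phi_ne^{\ii\theta_n}+\phi_{-n}e^{-\ii\theta_n}.
\]

As in bifurcation from a simple eigenvalue \cite{CR}, we divide the equations of the new mode by its amplitude. For $\ep\ne0$ let $P_\ep=P'+\ep^{-1}P''$, and define $\cS:\mathbb F\times\C^n\to\E$ by
\[
\cS(z,\hat\mu,\alpha)=P_\ep(Bz-M^{-1}Y_{\hat\mu})+\sum_{i=1}^n\alpha_iG_i .
\]
Let also $\ft_i=M^{-1}\partial_iU$ for $i<n$, and $\ft_n=\ep^{-1}M^{-1}\partial_nU$. The expressions divided by $\ep$ are holomorphic in $w$ and vanish at $w_*$. Hence there is a linear map $\cS_*$ such that, in fixed analytic norms and for $\vartheta\le1$,
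\begin{equation}\label{close}
\|w-w_*-\ep w_1\|\le\vartheta|\ep|\quad\Longrightarrow\quad\cS=\cS_*+O(|\ep|+\vartheta),\quad\ft_i=\ft_i^*+O(|\ep|+\vartheta).
\end{equation}

\begin{lemma}\label{Sinv}
The map $\cS_*$ is invertible.
\end{lemma}
\begin{proof}
Both spaces have dimension $2n$. Suppose that $\cS_*(z,\hat\mu,\alpha)=0$. Let $\zeta$, independent of $\theta_n$, be defined by $P\zeta=z$ and $(I-P)(\sD_*\zeta-M_*^{-1}Y_{\hat\mu})=0$. With $h=M_*\zeta$, the $\E'$-component of the equation says that
\[
\cL_*h-Y_{\hat\mu}=-\sum_{i<n}\alpha_iM_*G_i .
\]
Pairing with $\partial_kU_*$ and using Lemma \ref{ham} gives $\alpha_k=0$ for $k<n$. So $(0,h,\hat\mu)$ is a deformation.

At $w=w_*+\ep w_1$ we have $\cF(w)=O(\ep^2)$, and therefore
\[
P''(Bz-M^{-1}Y_{\hat\mu})=P''M^{-1}(\cL M\zeta-Y_{\hat\mu})+O(\ep^2).
\]
The last bracket vanishes at $\ep=0$. Its derivative there is $-X''[h,U_1]-DY_{\hat\mu}U_1$ plus an element of the range of $\cL_*$, which is annihilated by $P''M_*^{-1}$. By \eqref{dO},
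\begin{equation}\label{limS}
\lim_{\ep\to0}\ep^{-1}P''M^{-1}(\cL M\zeta-Y_{\hat\mu})=-\ii\dot\Omega_n\psi_n-\ii\dot\Omega_{-n}\psi_{-n}.
\end{equation}
The $\E''$-component of the equation is thus $-\dot\Omega_n\ft_n^*+\alpha_nG_n=0$. Hence $\alpha_n=\dot\Omega_n=0$, and \eqref{uniq} gives $(z,\hat\mu)=0$.
\end{proof}

\subsection{Iterative reduction}
The parameters $\ep,\kappa$ are now complex, and $\xi=\ep^2$. A family $w(\ep,\kappa)$ is \emph{symmetric} if $w(\bar\ep,\bar\kappa)$ is the complex conjugate of $w(\ep,\kappa)$, and $w(-\ep,\kappa)$ is its translate by $\pi$ in $\theta_n$. A function is \emph{flat} on a set if it vanishes there with all its derivatives.

\begin{prop}\label{kam}
Let the extension of $w_*$ satisfy $\mathrm M(4\gamma,\tau)$. There are $r,s>0$ and a symmetric family $w(\ep,\kappa)$, of class $C^\infty$ in the norm $\|\cdot\|_s$ for $|\xi|\le r$, $|\kappa|\le1$, with the following properties.

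{\rm (1)} The quantities $\mu$, $m$ and $(jd_j)_{|j|>n}\in\ell^\infty$ are $C^\infty$ functions of $(\xi,\kappa)$.

{\rm (2)} Let $K$ be the set of $(\xi,\kappa)$ where $\mathrm M(\gamma,\tau)$ holds. On $K$, $w$ is a reduced torus. Moreover $\cF(w)$, $\bar\partial w$ and the $\bar\partial$-derivatives of the functions in {\rm (1)} are flat on $K$.

{\rm (3)} We have $w=w_*+\ep w_1+\ep^2(\kappa w_2+\hat w(\kappa))+O(\ep^3)$, where the variation $\hat w(\kappa)$, written as in \eqref{var} at $w_*$, satisfies $(P\zeta,\hat\mu)\in\mathbb F$.
\end{prop}

\subsection{Proof of Proposition \ref{kam}}

\subsubsection{The Newton step}
Let $w$ be a symmetric family satisfying the hypothesis of \eqref{close}, with $\ep$ and $\vartheta$ small. We define a correction $\hat w$ of the form \eqref{var}. First put
\[
(z,\hat\mu,\alpha)=-\cS^{-1}P_\ep\Phi^{-1}E_1,\qquad P\zeta=z .
\]
Then solve successively, by Lemma \ref{hom},
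\begin{align*}
\sD(I-P)\zeta&=(I-P)(M^{-1}Y_{\hat\mu}-\Phi^{-1}E_1),\\
\sT\chi-\hat m&=-g(E_2+\cA\hat a),\\
[\sD,Z]+\hat\cN&=\Phi^{-1}\big(\hat m[\partial_x,\Phi]+\hat\cR\Phi-E_3\big).
\end{align*}
The correction is symmetric. By Proposition \ref{conj},
\[
\cF(w+\hat w)=(-\Phi G,0,0)+Q,\qquad G=\sum_{i<n}\alpha_iG_i+\ep\alpha_nG_n .
\]
Here $Q$ consists of the quadratic Taylor remainder, terms bilinear in $\cF(w)$ and $\hat w$, and the harmonics removed in Lemma \ref{hom}.

The counterterm $G$ is as small as $Q$. Indeed, let a plus sign denote quantities at $w+\hat w$. Lemma \ref{ham} gives $\cG^+((\Phi^+)^{-1}E_1^+,\ft_k^+)=0$ for all $k$. If $w+\hat w$ also satisfies the hypothesis of \eqref{close}, then the matrix $\cG^+((\Phi^+)^{-1}\Phi G_i,\ft^+_k)$ is close to the identity. Hence
\begin{equation}\label{G}
\|G\|\le C\|Q\|_0 .
\end{equation}

Suppose that $\cF(w)=O(\ep^{2k})$ with $k\ge1$. By symmetry $P''\Phi^{-1}E_1$ is odd in $\ep$, so it is $O(\ep^{2k+1})$. It follows that $\hat w=O(\ep^{2k})$.

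\subsubsection{The initial approximation}
The step can be applied, without removing any harmonic, to formal power series in $\ep$ with analytic coefficients. This is because all the operators to be inverted are invertible at $\ep=0$. It then turns an error $O(\ep^{2k})$ into an error $O(\ep^{4k})$.

Start from $w_*+\ep w_1+\ep^2\kappa w_2$, whose error is $O(\ep^2)$. Apply two formal steps and discard the terms of degree at least $8$. We obtain a symmetric polynomial $w^{\rm in}(\ep,\kappa)$ which satisfies (3) and $\cF(w^{\rm in})=O(\ep^8)$. Decrease $s_0$ so that its coefficients have finite norm $\|\cdot\|_{2s_0}$.

\subsubsection{The iteration}
Let $\nu_0$ be large, and for $\nu\ge\nu_0$ put
\[
N_\nu=4^\nu,\quad s_\nu=\tfrac12s_0(1+2^{-\nu}),\quad\fe_\nu=e^{-(3/2)^\nu},\quad r=\fe_{\nu_0}^{1/3},\quad r_\nu=rN_\nu^{-\tau-2}.
\]
The constants $c,C$ below do not depend on $\nu$ or $\nu_0$. Let $w^{(\nu_0)}=w^{\rm in}$ and $K_{\nu_0}=\{|\xi|\le r,\ |\kappa|\le1\}$. Given $w^{(\nu)}$, let $K_{\nu+1}$ be the subset of $K_\nu$ on which its non-resonant divisors satisfy $|\delta(l,j)|\ge\frac12\gamma\langle l\rangle^{-\tau}$ for $|l|\le N_\nu+1$. Using the maximum norm on $\C^2$, put
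\[
D_\nu=\{(\ep,\kappa):{\rm dist}((\ep^2,\kappa),K_\nu)<r_\nu\}.
\]
We construct symmetric holomorphic families $w^{(\nu)}$ on $D_\nu$ such that
\begin{equation}\label{ind}
\|\cF(w^{(\nu)})\|_{s_\nu}\le\fe_\nu,\qquad\|B_\nu^2\|\le\fe_\nu^{1/7},\qquad\|\langle\partial_\theta\rangle^3\hat w^{(\nu)}\|_{s_{\nu+1}}\le\fe_\nu^{4/5}.
\end{equation}
Here $\hat w^{(\nu)}=w^{(\nu+1)}-w^{(\nu)}$ is defined on $D_{\nu+1}$ and vanishes to order $8$ at $\ep=0$. For $\nu=\nu_0$, the first two quantities are $O(r^4)$ and $O(r^{1/2})$, as required.

Assume that $w^{(\nu)}$ has been constructed. Since $w^{(\nu)}(0,\kappa)=w_*$, the set $K_{\nu+1}$ contains $\{0\}\times\{|\kappa|\le1\}$. By the Schwarz lemma, dividing by $\ep$ a holomorphic function on $D_{\nu+1}$ which vanishes at $\ep=0$ costs at most the factor
\begin{equation}\label{div}
r_{\nu+1}^{-1/2}\le C^\nu\fe_\nu^{-1/6}.
\end{equation}
Applied to the corrections, this shows that the hypothesis of \eqref{close} holds with $\vartheta$ as small as we wish.

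By Cauchy's estimate and \eqref{ind}, the $(\xi,\kappa)$-derivatives of $m$ and of the $d_j$ are bounded by $C$ on $D_{\nu+1}$. The divisors with $|l|\le N_\nu+1$ are thus at least $cN_\nu^{-\tau}$ on $D_{\nu+1}$, and Lemma \ref{hom} applies there with $N=N_\nu$. Let $\hat w^{(\nu)}$ be the resulting Newton correction.

Each of the finitely many losses of derivatives costs a factor $C^\nu$, at the expense of a fixed fraction of $s_\nu-s_{\nu+1}$. The harmonics removed contribute $O(e^{-c2^\nu})$. By \eqref{div} and \eqref{G},
\[
\|\langle\partial_\theta\rangle^3\hat w^{(\nu)}\|_{s_{\nu+1}}\le C^\nu\fe_\nu^{5/6},\qquad
\|\cF(w^{(\nu+1)})\|_{s_{\nu+1}}\le C^\nu\big(\fe_\nu^{5/3}+e^{-c2^\nu}\big)\le\fe_{\nu+1}.
\]

It remains to estimate $B^2$. We work at $w^{(\nu)}$ and write $\approx$ for equality up to $C^\nu\fe_\nu^{5/6}$. From $\cL\partial_iU=\partial_i\cC E_1$, Proposition \ref{conj}(2) and \eqref{div}, we get $\sD\ft_i\approx0$. Inverting the blocks with $|l|\le N_\nu$, and using analyticity for the others, we find $\ft_i\approx P\ft_i$. Then, by Lemma \ref{ham},
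\[
BP\ft_i\approx0,\qquad\cG(P\ft_i,P\ft_k)\approx0,\qquad\cG(Bz,P\ft_k)\approx-\cG(z,BP\ft_k)\approx0
\]
for every unit vector $z\in\E$. Expand $Bz$ in the basis $(P\ft_i,G_i)$. The last two relations show that the coefficients of the $G_i$ are $\approx0$, and the first then gives $B^2z\approx0$. Hence $\|B_{\nu+1}^2\|\le C^\nu\fe_\nu^{5/6}\le\fe_{\nu+1}^{1/7}$. This completes the induction.

\subsubsection{Convergence}
Let $\varphi_\nu(\xi,\kappa)$ be a real cutoff, invariant under conjugation, equal to $1$ within distance $r_{\nu+1}/4$ of $K_{\nu+1}$ and supported within distance $r_{\nu+1}/2$. We can take its derivatives of order $k$ to be $O(r_{\nu+1}^{-k})$. Put
\[
w=w^{\rm in}+\sum_{\nu\ge\nu_0}\varphi_\nu\hat w^{(\nu)},\qquad s=s_0/3 .
\]
By Cauchy's estimates the series converges in $C^\infty$. The quantities in (1) are even in $\ep$ at each step, hence holomorphic in $\xi$. This proves (1), and (3) is inherited from $w^{\rm in}$.

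On $K_\nu$, the divisors of $w$ and of $w^{(\nu)}$ with $|l|\le N_\nu+1$ differ by $O(N_\nu\fe_\nu^{4/5})$. By induction $K\subset K_\nu$ for all $\nu$. Near each point of $K$ the partial sums of the series are therefore the holomorphic functions $w^{(\nu)}$. Now (2) follows from \eqref{ind} and Cauchy's estimates. \qed

\section{Measure estimates}

Let the extension of $w_*$ satisfy $\mathrm M(4\gamma,\tau_0)$. We apply Proposition \ref{kam} with $\tau=2n+6(\tau_0+1)$.

\subsection{Transversality}

\begin{lemma}\label{taylor}
There are deformations $v(\kappa)=v(0)+\kappa v^0$ of $w_*$, with $\eta_k=\delta_{kn}$ and $\dot\Omega_n=0$, such that
\[
\Gamma(\xi,\kappa)=\Gamma_*+\xi\,\dot\Gamma(v(\kappa))+O(\xi^2)\qquad\text{for }\Gamma=m,\ \mu_2,\ \Omega_j\quad(|j|>n).
\]
In particular, $v(0)$ and $v^0$ form a basis of $\mathcal V_n(w_*)$.
\end{lemma}
\begin{proof}
By Proposition \ref{kam}(2), the Taylor series at $\ep=0$ is a series in $\ep$ alone, and it solves the equations formally. Write $U=U_*+\ep U_1+\ep^2U_2+\ep^3U_3+\cdots$ and $\mu=\mu_*+\ep^2\dot\mu+\cdots$. Then
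\[
\cL_*U_2=Y_{\dot\mu}+\tfrac12X''[U_1,U_1],\qquad
\cL_*U_3=DY_{\dot\mu}U_1+X''[U_1,U_2]+\tfrac16X'''[U_1,U_1,U_1].
\]
By symmetry, $U_2$ contains only even harmonics of $\theta_n$. The first equation therefore gives
\[
U_2=h+\tfrac12\phi_{nn}e^{2\ii\theta_n}+\tfrac12\phi_{-n,-n}e^{-2\ii\theta_n},
\]
where $v(\kappa):=((\delta_{kn})_k,h,\dot\mu)$ is a deformation. Applying $P''M_*^{-1}$ to the second equation gives $\dot\Omega_n=0$.

The equations $(\cL+\ii\Omega_j)\phi_j=0$ and $(\omega\cdot\partial_\theta-a\partial_x)y=-m$ give, at order $\ep$,
\begin{equation}\label{first}
\partial_\ep\phi_j|_{\ep=0}=\phi_{jn}e^{\ii\theta_n}+\phi_{j,-n}e^{-\ii\theta_n},\qquad\partial_\ep y|_{\ep=0}=y_ne^{\ii\theta_n}+y_{-n}e^{-\ii\theta_n}.
\end{equation}
At order $\ep^2$ we average them in $\theta_n$ and apply $[M_*^{-1}\,\cdot\,]$ and $[\cA_*\,\cdot\,]$ respectively. This yields \eqref{dO} and \eqref{dm}, with $\partial_\xi\Omega_j$ and $\partial_\xi m$ on the left.

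Finally, $v(\kappa)-v(0)-\kappa v^0$ has coordinates in $\mathbb F$ by Proposition \ref{kam}(3), so it vanishes by \eqref{uniq}.
\end{proof}

By Lemma \ref{odd}, $\Omega_j+\Omega_{-j}$ is flat on $K$. So at real points of $K$ the forms $\Gamma$ and their derivatives are real. Off $K$ the functions $\Omega_{-j}$ and $-\Omega_j$ may differ, but the next lemma holds whichever of them is used in a form.

Write each $\Gamma\in\cZ_n\setminus\{\mu_2\}$ as $q\Omega_{n+1}+pm$ plus at most three terms $d_j$, and put $|\Gamma|=1+|q|+|p|$. Let $\cZ'\subset\cZ_n$ be the set of forms
\[
q\Omega_{n+1}+pm,\qquad q\Omega_{n+1}+\Omega_j,\qquad q\Omega_{n+1}+\Omega_j+\Omega_k .
\]
We call a form \emph{regular} if it lies in $\cZ'$ or if $|\Gamma|\ge C_1$, for a large constant $C_1$.

\begin{lemma}\label{trans}
There are $C_1,C$ and a compact interval $I\subset[-1,1]$ such that the following holds for all small $\rho>0$. Let $\Sigma=\{0<\xi\le\rho,\ \kappa\in I\}$, with the Lebesgue measure of the coordinates $(\xi,\kappa\xi)$. Let $\Gamma$ be regular.

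{\rm (1)} For all $t\in\R$ and $\vartheta>0$, the subset of $\Sigma$ where $|\Gamma+t|<\vartheta$ has measure at most $C\vartheta$.

{\rm (2)} If $|q|\le3$ and $\kappa\in I$, then $\dot\Gamma:=\dot\Gamma(v(\kappa))$ satisfies $|\dot\Gamma|\ge1/C$, and
\[
|\Gamma(\xi,\kappa)-\Gamma(\xi',\kappa)-\dot\Gamma\cdot(\xi-\xi')|\le\tfrac1{10}|\dot\Gamma||\xi-\xi'|\qquad\text{for complex }|\xi|,|\xi'|\le3\rho .
\]
\end{lemma}
\begin{proof}
The vector $\nabla_*\Gamma=(\dot\Gamma(v(0)),\dot\Gamma(v^0))$ is nonzero for every $\Gamma\in\cZ_n$, by (T2). The term $d_j$ contributes $O(1/j)$ to it. By (T1), $|\nabla_*\Gamma|\ge c|\Gamma|$ when $|\Gamma|$ is large. A sequence of distinct forms in $\cZ'$ with fixed $(q,p)$ has $j+k=p\neq0$ and $|j|,|k|\to\infty$. Its vectors converge to $\nabla_*(q\Omega_{n+1}+pm)\ne0$. Hence $|\nabla_*\Gamma|\ge c|\Gamma|$ for all regular forms. In the coordinates $(\xi,\kappa\xi)$ the set $\Sigma$ is a triangle, on which $\nabla\Gamma=\nabla_*\Gamma+O(\rho|\Gamma|)$. This proves (1).

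For all but countably many $\kappa$, none of the numbers $\dot\Gamma(v(\kappa))$ with $\Gamma\in\cZ_n$ vanishes. Fix such a value in $(-1,1)$. Since $\dot m\neq0$ there, the same argument gives $|\dot\Gamma(v(\kappa))|\ge c|\Gamma|$ for the regular forms with $|q|\le3$. This bound persists on an interval $I$. Now (2) follows, because the second derivatives of $\Gamma$ are $O(|\Gamma|)$ and $\bar\partial\Gamma=0$ at $\xi=0$.
\end{proof}

The same proof shows that $\Omega_{n+1}$ and $\mu_2$ have nonzero gradients on $\Sigma$. From now on we discard the countably many $\kappa$ just mentioned when working with a fixed $\kappa$.

Let $K_\R$ be the subset of $\Sigma$ where $\mathrm M(2\gamma,\tau)$ holds. For $\kappa\in I$ define the compact set and the sawtooth domain
\[
\Xi_\kappa=\{0\}\cup\{\xi:(\xi,\kappa)\in K_\R\},\qquad\cD_\kappa=\{\xi\in\C:{\rm dist}({\rm Re}\,\xi,\Xi_\kappa)<{\rm Im}\,\xi<\rho\}.
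\]
On $\overline{\cD_\kappa}$ we let $\ep$ be the principal square root of $\xi$.

\begin{lemma}\label{meas}
For small $\rho$, the set $K_\R$ has positive measure and $\overline{\cD_\kappa}\times\{\kappa\}\subset K$. At almost every point of $K_\R$, both $w$ and its extension are non-resonant.
\end{lemma}
\begin{proof}
A non-resonant divisor $\delta(l,j)$ of $w$ or of its extension is of one of two kinds. It may be a constant $\omega\cdot l'$, with $0\neq l'\in\Z^n$, $\jj\cdot l'=0$ and $|l'|\le|l|+2$. In that case it is controlled by the Melnikov condition at $w_*$. Otherwise it is a real constant plus a form in $\cZ'$, and $|q|\le2$ for the divisors of $w$ itself. The inclusion now follows from Lemma \ref{trans}(2) and Lemma \ref{cone}.

Fix $l$ and $\vartheta\le1$. We claim that the subset of $\Sigma$ where some non-constant $\delta(l,j)$ has modulus less than $\vartheta$ has measure $O(\vartheta^{1/2})$. If $|j|$ and $|j'|$ exceed $\vartheta^{-1/2}+n$, then $\delta(l,j)=\omega\cdot l-m\jj\cdot l+O(\vartheta^{1/2})$, and one application of Lemma \ref{trans}(1) handles all such $j$. There are $O(\vartheta^{-1/2})$ other values of $j$, and each contributes $O(\vartheta)$. This proves the claim.

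Since $\delta(l,j)=\delta_*(l,j)+O(\rho\langle l\rangle)$, the conditions defining $K_\R$ hold on all of $\Sigma$ when $\langle l\rangle^{\tau_0+1}\le c/\rho$. The others remove a set of measure at most
\[
C\sum_{\langle l\rangle^{\tau_0+1}>c/\rho}\langle l\rangle^{-\tau/2}\le C\rho^3,
\]
whereas $\Sigma$ has measure $c\rho^2$. The claim and the Borel--Cantelli lemma also give a Melnikov condition for the extension, almost everywhere on $K_\R$.

Now consider one of the sequences \eqref{third}, for $w$ or for its extension. Its terms are real constants plus forms in $\cZ_n$, and only finitely many of these forms are not regular. For each of those, $\partial_\xi\Gamma$ is continuous on $\overline{\cD_\kappa}$, holomorphic inside, and nonzero at $\xi=0$. By Lemma \ref{riesz} and Fubini's theorem, it is nonzero almost everywhere on $K_\R$. So, near almost every point of $K_\R$, the bound of Lemma \ref{trans}(1) holds uniformly for all the forms of the sequence. The Borel--Cantelli lemma completes the proof.
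\end{proof}

\subsection{Propagation of the twist}
Fix $\kappa\in I$ and integers $N'>N\ge n$, and write $\cD=\cD_\kappa$. We consider the finitely many sequences \eqref{third} of $w$ with $|j|,|k|\le N'$. For $A\ge1$, let $S_A$ be the set of $\xi\in\overline\cD\setminus\{0\}$ at which all their terms have modulus at least $A^{-1}\langle l\rangle^{-A}$.

\begin{lemma}\label{cont}
At each point of $\bigcup_AS_A$ there are triples $v_1,v_2,u_{n+1},\dots,u_N$ solving \eqref{def}, with $\eta=0$ for $v_1,v_2$ and $\eta_i=\delta_{ik}$ for $u_k$, which have the following properties.

{\rm (1)} The values on them of $\dot m$, $\dot\mu$ and $\dot\Omega_j$, $n<j\le N'$, are continuous on each $S_A$ and holomorphic in its interior.

{\rm (2)} If $n\ge2$ and $\xi\to0$ along the imaginary axis, these values tend to the corresponding values on deformations $v(\kappa),v^0,u_{n+1}^*,\dots,u_N^*$ of $w_*$. Here $u_k^*$ has $\eta_i=\delta_{ik}$ and $\dot\Omega_n=0$.

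{\rm (3)} If $n=1$, the same limits exist. They are polynomials in $(\bc,\kappa)$ divided by $(2\dot\Omega_2-\dot\Omega_3)(v(\kappa))$, and for $\bc=0$ they are given by {\rm (2)}.
\end{lemma}
\begin{proof}
Take $v_1=(0,\partial_\xi U,\partial_\xi\mu)$ and $v_2=\xi^{-1}(0,\partial_\kappa U,\partial_\kappa\mu)$. They solve \eqref{def} because $\cF(w)$ is flat on $K$. A functional $\dot\Gamma$ takes the values $\partial_\xi\Gamma$ and $\xi^{-1}\partial_\kappa\Gamma$ on them. By Lemma \ref{taylor}, these tend to $\dot\Gamma(v(\kappa))$ and $\dot\Gamma(v^0)$.

To define $u_k$, put $R_k=M^{-1}X''[\phi_k,\phi_{-k}]$ and $(z,\dot\mu,\alpha)=\cS^{-1}P_\ep R_k$. Let $h=M\zeta$, where
\[
P\zeta=z,\qquad(I-P)(\sD\zeta-M^{-1}Y_{\dot\mu}-R_k)=0 .
\]
Then \eqref{def} holds up to the term $M(\sum_{i<n}\alpha_iG_i+\ep\alpha_nG_n)$. By Lemmas \ref{ham} and \ref{odd},
\[
\bar\varrho(X''[\phi_k,\phi_{-k}],\partial_iU)=\bar\varrho(X''[\partial_iU,\phi_k],\phi_{-k})=\bar\varrho((\cL+\ii\Omega_k)\partial_i\phi_k,\phi_{-k})=0 .
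\]
Pairing the equation with the $\partial_iU$ therefore gives $\alpha=0$.

All the quantities in (1) are obtained from $w$ by finitely many holomorphic operations and block inversions. On $S_A$ the inversions lose a fixed power of $\langle l\rangle$, so the Fourier series converge uniformly. This proves (1).

The construction of $u_k$ uses only $\mathrm M(\gamma,\tau)$, and $P''R_k$ vanishes at $\ep=0$. So $u_k$ tends to a deformation $u_k^*=(\eta,M_*\zeta_*,\dot\mu_*)$ of $w_*$. The $\E''$-component of the limiting finite-dimensional system says that
\[
\lim_{\ep\to0}\ep^{-1}P''M^{-1}\big(\cL M\zeta_*-Y_{\dot\mu_*}-X''[\phi_k,\phi_{-k}]\big)=0 .
\]
By \eqref{first}, the derivative of $X''[\phi_k,\phi_{-k}]$ at $\ep=0$ is $C_{nk}e^{\ii\theta_n}+C_{-n,k}e^{-\ii\theta_n}$. The computation leading to \eqref{limS} then shows that $\dot\Omega_n(u_k^*)=0$.

Let $n\ge2$. The extension of $w_*$ is non-resonant. Lemma \ref{cone} applies at $\xi_0=0$ to all the forms in our sequences: to the regular ones by Lemma \ref{trans}(2), and to the finitely many others for small $\xi$. Hence a segment of the imaginary axis ending at $0$ lies in one $S_A$. We may pass to the limit in \eqref{dO} and \eqref{dm} along it. At $\xi=0$ all the data are independent of $\theta_n$, and the formulas become those of $w_*$. This proves (2).

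For $n=1$ the same argument applies, except to the \emph{exceptional} divisors of Proposition \ref{origin}, which vanish at $\xi=0$. Such a divisor $\delta$ has indices $(j,k,l)$ with $l=\pm1$, and
\[
\delta=\pm\xi(2\dot\Omega_2-\dot\Omega_3)(v(\kappa))+O(\xi^2).
\]
Let $i=j+k+l$, and let $\mathfrak n_{jk}$ be the coefficient of $e^{\ii l\theta}e_i$ in $M^{-1}X''[\phi_j,\phi_k]$. The corresponding term of $\phi_{jk}$ is $\mathfrak n_{jk}(\ii\delta)^{-1}e^{\ii l\theta}\phi_i$. Its contribution to $[M^{-1}X''[\phi_{jk},\phi_{-k}]]$ is
\[
\mathfrak n_{jk}\,\mathfrak n_{i,-k}/(\ii\delta),
\]
where $(i,-k,-l)$ is again exceptional. By Lemma \ref{num}, this has a limit of the form stated in (3), which is zero for $\bc=0$.

The remaining terms tend to the values at the origin. There $v^0$ and $\mathbb F$ do not depend on $\bc$. The deformations $v(\kappa)$ and $u_k^*$ are determined by $\eta$, by $\dot\Omega_1=0$, and by $\dot\mu\in\kappa\dot\mu^0+\mathbb F$ and $\dot\mu\in\mathbb F$ respectively. So these values are polynomials in $(\bc,\kappa)$.
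\end{proof}

\begin{prop}[Quasi-analyticity]\label{qa}
There is a set $\mathcal X\supset\mathcal X_0$ as in Theorem \ref{thm2} such that, if $n\ge2$ or $\bc\notin\mathcal X$, the torus $w$ has twist at almost every point of $K_\R$.
\end{prop}
\begin{proof}
\emph{Step 1: reduction to determinants.} Since $\cS$ is invertible, the map $(z,\dot\mu)\mapsto Bz-PM^{-1}Y_{\dot\mu}$ on $\E\times\C^2$ has rank at least $n$. So the deformations of $w$ with $\eta=0$ form a space of dimension at most $n+2$. The trivial ones form a subspace of dimension $n$, by \eqref{close}. Hence, modulo trivial ones, the deformations with $\eta_k=0$ for $k>N$ form a space of dimension at most $N-n+2$.

Let $\Delta(\xi)$ be the determinant of the functionals
\[
\dot\Omega_{n+1},\dots,\dot\Omega_N,\ \dot\Gamma',\ \dot\Gamma''
\]
on the $N-n+2$ vectors of Lemma \ref{cont}, with $N'$ large enough. Condition (T1) holds for $w$ if $\Delta\ne0$ for the pair $(\Gamma',\Gamma'')=(\Omega_{N+1},m)$. Condition (T2) holds for a form $\Gamma$ if $\Delta\neq0$ for one of the pairs $(\Gamma,\Omega_{N+1})$ and $(\Gamma,m)$. We choose a pair which is independent on $\mathcal V_N(w_*)$; for $n=1$ we make this choice at $\bc=0$.

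If $n\ge2$, Lemma \ref{cont}(2) shows that $\Delta$ has a nonzero limit as $\xi\to0$ along the imaginary axis. Indeed, the limiting vectors are independent modulo trivial deformations, and a combination of them annihilated by all the functionals lies in $\mathcal V_N(w_*)$ and is zero there.

If $n=1$, the limit is a rational function of $(\bc,\kappa)$ whose numerator does not vanish identically in $\kappa$ at $\bc=0$. The values of $\bc$ for which it does vanish identically form a proper algebraic set. We let $\mathcal X$ be the union of $\mathcal X_0$ and these countably many sets. For $\bc\notin\mathcal X$ all the limits are nonzero, after discarding countably many more values of $\kappa$.

By Fubini's theorem, it now suffices to show that each $\Delta$ is nonzero almost everywhere on $\Xi_\kappa\cap\bigcup_AS_A$.

\emph{Step 2: continuation across the resonance curves.} Let $\Gamma_1,\dots,\Gamma_d$ be the forms in our sequences which are not regular. They are holomorphic and non-constant on $\cD$. Let $\mathcal Q\subset\cD$ be the set where at least one of them is real. By Lemma \ref{cone}, the regular forms in our sequences satisfy $|{\rm Im}\,\Gamma|\ge c\,{\rm Im}\,\xi$ on $\cD$. So every compact subset of $\cD\setminus\mathcal Q$ lies in some $S_A$, and $\Delta$ is holomorphic on $\cD\setminus\mathcal Q$. Near $0$ the imaginary axis avoids $\mathcal Q$. By Step 1, $\Delta\not\equiv0$ on some component of $\cD\setminus\mathcal Q$.

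We claim that this holds on every component. The set $\mathcal Q$ is the zero set of the nonzero real analytic function $\prod{\rm Im}\,\Gamma_i$. So it is locally an analytic arc outside a closed discrete subset $\mathcal Q_0$ of $\cD$. We include in $\mathcal Q_0$ the critical points of the $\Gamma_i$. Near a point of $\mathcal Q\setminus\mathcal Q_0$, choose a holomorphic coordinate in which $\mathcal Q$ is the real axis. Each $\Gamma_i$ is either non-real at that point, or real on the axis with nonzero derivative.

By the Borel--Cantelli lemma, a short segment of this axis contains a compact set $\Xi'$ of positive measure which lies in one $S_A$. By Lemma \ref{cone}, small sawtooth domains above and below $\Xi'$ have their closures in $S_{A'}$ for some $A'$. Thus $\Delta$ is continuous on the union of the two closures. If $\Delta\equiv0$ on one side, then $\Delta=0$ on $\Xi'$, and $\Delta\equiv0$ on the other side by Lemma \ref{riesz}. Since $\cD\setminus\mathcal Q_0$ is connected, the claim follows.

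\emph{Step 3: the real boundary.} Suppose that $\Delta$ vanishes on a subset of $\Xi_\kappa\cap S_A$ of positive measure. By Lemma \ref{riesz}, this subset has a density point at which all the $\partial_\xi\Gamma_i$ are nonzero. Take a compact part $\Xi'$ of it, of positive measure, close to that point. By Lemma \ref{cone}, a small sawtooth domain above $\Xi'$ lies in $\cD\setminus\mathcal Q$ and has its closure in $S_{2A}$. Lemma \ref{riesz} gives $\Delta\equiv0$ there, which contradicts Step 2.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{open}]
In view of Lemma \ref{meas} and Proposition \ref{qa}, only the embedding property is left. Write $\theta=(\theta',\theta_n)$. At each $\theta'$, the operator $M_*^{-1}$ sends the $\partial_iU_*$ into the span of the $e_j$ with $|j|<n$, and it sends $\phi_{\pm n}$ to $e_{\pm n}$. Hence
\[
(\theta',z)\mapsto U_*(\theta')+z\phi_n(\theta')+\bar z\phi_{-n}(\theta')
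\]
is a bi-Lipschitz embedding for $z$ in a small disc. The map $U$ differs from its restriction to $z=\ep e^{\ii\theta_n}$ by $O(\ep^2)$ in $C^1(\T^n)$. In the variables $(\theta',z)$ this difference has Lipschitz constant $O(\ep)$. So $U$ is an embedding for small $\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Starting from the origin, Theorem \ref{open} produces good tori $w^n$ of dimensions $n=1,2,\dots$, with amplitudes $\ep_n$ and frequencies $(\omega_1,\dots,\omega_n)$. We label their other data by the subscript $n$. Let $\varpi^n$ be given by \eqref{phys}. The Melnikov condition gives $\varpi^n\cdot l\ne0$ when $l\ne0$ and $\jj\cdot l=0$. By avoiding countably many values of $\mu_2$, we make $\varpi^n$ rationally independent.

Let $t_j=\ii(\psi_j-\psi_{-j})$. We regard $B_n$ as a matrix acting on the modes $e_j$ with $|j|\le n$, and extend it by zero. Given $w^{n-1}$ and any $\vartheta_n>0$, all sufficiently small $\ep_n$ satisfy
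\begin{gather*}
\|w^n-w^{n-1}\|_\circ+\max_{k\le n}\|B_n-B_{n-1}\|_{H^k\to H^k}\le\vartheta_n,\\
\sup_\theta\|\ep_n^{-1}M_n^{-1}\partial_nU_n-t_n\|_\varrho\le2^{-n}\vartheta_n,\\
\sup_\theta\|M_n^{-1}\partial_jU_n-M_{n-1}^{-1}\partial_jU_{n-1}\|_\varrho\le2^{-j}\ep_j\vartheta_n\qquad(j<n).
\end{gather*}
We take $\sum\vartheta_n$ small, and at most $1/10$.

Then $V_n$ and $\beta_n$ converge uniformly on $\T^\N\times\{|{\rm Im}\,x|\le\sigma\}$, and $x\mapsto x+\beta_n$ is $C^1$-close to the identity there. So $U_n$ converges uniformly for $|{\rm Im}\,x|\le\sigma/2$ to a function $U$ with $|U|\le\delta_0$. Also $\mu$ converges, so that $\varpi^n_j\to\varpi_j$ for each $j$. On each $H_0^k$, the operators $\Phi_n^{\pm1}$ and $B_n$ converge in norm. The operators $M_n^{\pm1}$ are uniformly bounded there and converge strongly, uniformly in $\theta$, to limits $M^{\pm1}$.

(1) We can pass to the limit in the time-integrated equation, so $U(\theta+\varpi t)$ solves \eqref{dch}. Once $w^n$ is fixed, the following two quantities are positive: the minimum of $|\varpi^n\cdot l|$ over $0<|l|\le n$, and the minimum of $\|U_n(\theta)-U_n(\theta')\|_{L^2}$ over points of $\T^n$ at distance at least $1/n$. We choose $\sum_{k>n}\vartheta_k$ so small that the same quantities stay positive in the limit. Since $n$ is arbitrary, $\varpi$ is rationally independent and $U$ is injective.

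(2) The functions $\partial_iU_n(\theta+\varpi^nt)$ solve the linearized equation, which preserves $\varrho$. Since $\varpi^n$ is rationally independent, $\varrho(\partial_iU_n,\partial_kU_n)$ is constant on $\T^n$, and it is zero by Lemma \ref{ham}. The derivatives $\partial_jU_n$ converge uniformly in $H^{1/2}_0$, and
\[
\partial_jU=\ep_jM(t_j+r_j),\qquad\|r_j\|_\varrho\le2^{-j}/10 .
\]
In particular, their closed span is isotropic.

Fix $\theta$, and let $T$ be the closed span of the orthogonal vectors $t_j$. Define $Q$ by $Qt_j=r_j$, with $Q=0$ on the orthogonal complement $T^\perp$. Then $\|Q\|\le1/10$, and the closed span of the $\partial_jU$ is $M(I+Q)T$. Let $\varrho'$ be the pull-back of $\varrho$ by the isomorphism $M(I+Q)$. By \eqref{near},
\[
|\varrho'(h,k)-\varrho(h,k)|\le\tfrac23\|h\|_\varrho\|k\|_\varrho .
\]
Suppose that a vector is $\varrho'$-orthogonal to $T$. Since $T$ is $\varrho'$-isotropic, so is its component $h$ in $T^\perp$. Now $T$ is spanned by the functions $\sin(\theta_j+jx)$ and $T^\perp$ by the functions $\cos(\theta_j+jx)$. So there is $k\in T$ with $\|k\|_\varrho=\|h\|_\varrho$ and $\varrho(h,k)=\|h\|_\varrho^2$. It follows that $h=0$, which proves (2).

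(3) Put $R(\theta)e_{\pm j}=e^{\pm\ii\theta_j}e_{\pm j}$, and let $\mathcal B_n=-B_n/(1+\mu_1)$, with $\mu$ taken at $w^n$. On functions of charge $0$ we have $\varpi^n\cdot\partial_\theta-DX(U_n)=\cL_n/(1+\mu_1)$. Let $z$ be a trigonometric polynomial of zero mean and of degree at most $n$. Then $Rz\in\E$, and so
\[
(M_nR)(\theta+\varpi^nt)\,(I+t\mathcal B_n)z
\]
solves the equation linearized at $U_n$. Pass to the limit, with $\Upsilon=MR$ and $\mathcal B=\lim\mathcal B_n$, and extend to $z\in H^1_0$ by density.

Finally, at step $n$ the admissible parameters form a set of positive measure, on which $\omega_{n+1}=\Omega_{n+1}$ has nonzero gradient. So its admissible values do not form a null set, whatever the earlier choices were. By Fubini's theorem, the attainable vectors $(\omega_2,\dots,\omega_n)$ do not form a null set either. Here $\omega_1=4$, and the ratios in the statement are the same for $\omega$ and for $\varpi$. They define a submersion on $\{\omega_2\ne8\}$, and the last assertion follows.
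\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The solutions are almost periodic because $U$ is continuous on $\T^\N$. Since $U$ is injective, each $e^{\ii\varpi_jt}$ is a continuous function of $u(t)$. If $u$ were quasi-periodic, all the $\varpi_j$ would therefore lie in a finitely generated group, which is impossible.

By \eqref{DX}, the linearized equation is a transport equation up to a bounded operator. Its solutions in $H^1_0$ are unique, by the $L^2$ energy estimate. They are thus $h(t)=\Upsilon(\theta+\varpi t)(I+t\mathcal B)\Upsilon(\theta)^{-1}h(0)$, which gives the bound.
\end{proof}

\appendix

\section{Resonances and twist at the origin}

\begin{lemma}\label{arith}
Let $k\ge1$ and $q\in\Z$. Let $j_1,\dots,j_d$, with $d\le3$, be integers with $|j_i|>k$, no two of them opposite, and suppose that $(q,d)\ne(0,0)$. If
\[
qk+\sum j_i=0\qquad\text{and}\qquad q\lambda_k+\sum\lambda_{j_i}=0,
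\]
then $k=1$ and, up to order, $(q;j_1,j_2,j_3)=\pm(-1;2,2,-3)$.
\end{lemma}
\begin{proof}
Separating the signs, we obtain two disjoint nonempty multisets of positive integers with equal sums and equal sums of $\lambda$. The sequences $\lambda_j$ and $\lambda_j/j$ are strictly decreasing for $j\ge1$. By the second fact $\lambda$ is strictly subadditive, so both multisets have at least two elements. Thus $q\neq0$, and the multiset not containing $k$ has two or three elements.

If it has three, then $|q|k>3k$ and $|q|\lambda_k<3\lambda_k$, which is absurd. So it has two, say $i\le j$. Then $|q|\lambda_k<2\lambda_k$, and the other multiset is $\{k,i+j-k\}$. With $\Delta_h=\lambda_h-\lambda_{h+1}$, the equation becomes
\[
\sum_{h=0}^{i-k-1}(\Delta_{k+h}-\Delta_{j+h})=0 .
\]
We have $\Delta_1=\Delta_2=2/5$. Also $\Delta_2>\Delta_3>\cdots$, because $4x/(1+x^2)$ is strictly convex for $x>\sqrt3$. Hence $k=1$ and $i=j=2$.
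\end{proof}

By \eqref{DX}, the origin is the reduced torus $w=(0,0,0,2,0,4J)$ of dimension $0$. It has $M=I$ and $d_j=\lambda_j$.

\begin{prop}\label{origin}
The origin is non-resonant, and its extension satisfies a Melnikov condition. Each sequence \eqref{third} of the extension tends to infinity in modulus. Its terms are nonzero, apart from the \emph{exceptional} terms of the first kind with
\[
(j,k,l)=\pm(2,2,-1),\quad\pm(3,-2,1),\quad\pm(-2,3,1).
\]
The origin has twist for $\bc\notin\mathcal X_0$, where $\mathcal X_0$ is a countable union of proper algebraic sets and $0\notin\mathcal X_0$.
\end{prop}
\begin{proof}
The origin is non-resonant because $\lambda_k\ne0$ and
\begin{equation}\label{cubic}
\lambda_j+\lambda_k-\lambda_{j+k}=\frac{4jk(j+k)(3+j^2+jk+k^2)}{(1+j^2)(1+k^2)(1+(j+k)^2)} .
\end{equation}
Since $\lambda_1=2$, the divisors of the extension are
\[
2l+\lambda_j-\lambda_{j+l},\qquad2l+\lambda_j+\lambda_k-\lambda_{j+k+l},\qquad2l+\lambda_k .
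\]
They all equal $2l+O(1)$, and the first tends to $2l$ as $|j|\to\infty$. The assertions about them follow from Lemma \ref{arith} and from $0<|\lambda_k|<2$ for $|k|\ge2$.

In dimension $0$ the deformations are all the triples $(\eta,0,\dot\mu)$. The coefficients of \eqref{dO} and \eqref{dm} depend only on $\bc$, and polynomially. Twist amounts to the non-vanishing of countably many determinants, so it suffices to prove it for $\bc=0$. In that case $X'''=0$ and
\[
X''[e_j,e_k]=\frac{2\ii(j+k)(3+j^2+jk+k^2)}{1+(j+k)^2}\,e_{j+k}.
\]
Put $\mathsf b_j=(1+j^2)/j$. By \eqref{cubic}, $\phi_{jk}=\frac12\mathsf b_j\mathsf b_ke_{j+k}$. With $i=j+k+l$, this gives
\begin{equation}\label{quartic}
X''[\phi_{jk},e_l]=\frac{\ii\,\mathsf b_j\mathsf b_k}{\mathsf b_i}\,(3+i^2-il+l^2)\,e_i .
\end{equation}
Hence, for positive $j\ne k$,
\[
C_{jk}=2\ii j(1+k^2)e_j,\qquad C_{jj}=\frac{3\ii(1+j^2)^2}{2j}\,e_j .
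\]
Moreover $a_k=2e_k$, $\partial_xy_k=\frac12(1+k^2)e_k$ and $\dot a=2\dot\mu_1+\dot\mu_2$. Formulas \eqref{dO} and \eqref{dm} become
\[
\dot m=2\dot\mu_1+\dot\mu_2+2\sum_k(1+k^2)\eta_k,\qquad
\dot\Omega_j=j\dot m+\lambda_j\dot\mu_1+\frac{(1+j^2)(3-j^2)}{2j}\,\eta_j .
\]
The coefficient of $\eta_j$ never vanishes. So $(\dot m,\dot\mu_1)$ are coordinates on $\mathcal V_N$, and $\dot\Omega_j=j\dot m+\lambda_j\dot\mu_1$ there for $j>N$. This proves (T1).

Condition (T2) follows from Lemma \ref{arith}, with $k=N+1\ge2$, for the forms built from the $\Omega_j$ alone. For the forms containing $m$, the coefficient of $\dot\mu_1$ is $q\lambda_{N+1}$ or $q\lambda_{N+1}+\lambda_{j_1}$. Since $0<|\lambda_{j_1}|<\lambda_{N+1}$, it vanishes only for the form $pm$, and then $\dot\Gamma=p\dot m\neq0$. Finally, the coefficient of $\dot m$ in $\dot\mu_2$ is $1+\sum_{k\le N}4k^2/(3-k^2)$. This equals $3$ for $N=1$ and is negative for $N\ge2$.
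\end{proof}

\begin{lemma}\label{num}
Let $n=1$ and let $(j,k,l)$ be exceptional. Then the coefficient $\mathfrak n_{jk}$ in the proof of Lemma \ref{cont} equals $\ep\,\mathfrak p(\bc)+O(\ep^2)$, where $\mathfrak p$ is a polynomial with $\mathfrak p(0)=0$.
\end{lemma}
\begin{proof}
Let $i=j+k+l$, and let a star denote functions at the origin. The coefficient of $e^{\ii l\theta}e_i$ in $M^{-1}(\cL+\ii\Omega_j+\ii\Omega_k)\phi^*_{jk}$ contains the exceptional divisor as a factor, so it is $O(\ep^2)$. The difference
\[
X''[\phi_j,\phi_k]-(\cL+\ii\Omega_j+\ii\Omega_k)\phi^*_{jk}
\]
vanishes at $\ep=0$. We differentiate it using \eqref{first}, and find
\[
\mathfrak p(\bc)e_i=X'''[e_j,e_k,e_l]+X''[\phi^*_{jk},e_l]+X''[\phi^*_{jl},e_k]+X''[\phi^*_{kl},e_j].
\]
This is polynomial in $\bc$. For $\bc=0$ the first term vanishes. By \eqref{quartic}, the other three are $\ii e_i/\mathsf b_i$ times $100,-50,-50$ for $(j,k,l)=(2,2,-1)$, and times $-50,100,-50$ for $(3,-2,1)$. In both cases the sum is zero. The remaining cases follow by symmetry.
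\end{proof}

\section{Sawtooth domains}

\begin{lemma}\label{cone}
Let $\xi_0$, $\Gamma(\xi_0)$ and $b\neq0$ be real. Suppose that $|{\rm Re}\,\xi-\xi_0|\le|{\rm Im}\,\xi|$ and
\[
|\Gamma(\xi)-\Gamma(\xi_0)-b(\xi-\xi_0)|\le\tfrac1{10}|b||\xi-\xi_0| .
\]
Then $|{\rm Im}\,\Gamma(\xi)|\ge\frac12|b||\xi-\xi_0|$, and $|\Gamma(\xi)+t|\ge\frac12|\Gamma(\xi_0)+t|$ for every real $t$.
\end{lemma}
\begin{proof}
The number $z=\Gamma(\xi)-\Gamma(\xi_0)$ satisfies $|{\rm Im}\,z|\ge\frac35|b||\xi-\xi_0|\ge\frac12|z|$. So any real number $t'$ is at distance at least $|t'|/2$ from $z$. Take $t'=-\Gamma(\xi_0)-t$.
\end{proof}

\begin{lemma}[Boundary uniqueness]\label{riesz}
Let $\Xi\subset\R$ be compact and nonempty, with diameter at most $\rho$, and let $\cD=\{{\rm dist}({\rm Re}\,\xi,\Xi)<{\rm Im}\,\xi<\rho\}$. If a function is continuous on $\overline\cD$, holomorphic in $\cD$, and zero on a subset of $\Xi$ of positive measure, then it vanishes identically.
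\end{lemma}
\begin{proof}
The domain $\cD$ is bounded by a rectifiable Jordan curve containing $\Xi$. By the theorem of F. and M. Riesz, a conformal map of the disc onto $\cD$ extends to a homeomorphism of the closures which is absolutely continuous on the circle. So the composed function vanishes on a subset of the circle of positive measure. A bounded holomorphic function in the disc with this property is zero. For both facts see \cite[Chapters 2 and 3]{Du}.
\end{proof}

\end{document}
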